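\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{specthm}{Theorem}
\newtheorem{speccor}[specthm]{Corollary}
\renewcommand{\thespecthm}{\Alph{specthm}}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Brnr}{\Br_{\mathrm{nr}}}
\newcommand{\KV}{K_0(\mathrm{Var})}
\newcommand{\KS}{K_0(\mathrm{Stck})}
\newcommand{\slie}{\mathfrak{sl}}
\newcommand{\tor}{\mathfrak{t}}
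\newcommand{\z}{\mathfrak{z}}
\newcommand{\Zt}{\widetilde{Z}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Generically free quotients]{Generically free quotients of simple groups:\\ the motivic class of $B\mathrm{PGL}_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quotients of generically free representations of a group $G$ approximate its classifying stack $BG$. We show that the expected formula $\{BG\} = \{G\}^{-1}$ in the Grothendieck ring of stacks over $\C$ is false for the simple group $G = \PGL_8$. We also show that, whenever $n$ is divisible by the cube of a prime, the Chow ring of $B\PGL_n$ grows under some extension of $\C$, so $B\PGL_n$ is not mixed Tate. The same holds for infinitely many finite simple groups. The obstruction used for such questions in earlier work, the unramified Brauer group, vanishes for all of these groups. We locate it instead in the centralizer of a finite subgroup, and in the Grothendieck ring we detect it through a pole of a rational function.
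\end{abstract}

\maketitle

Let $V$ be a representation of a simple linear algebraic group $G$ over $\C$. Once $V$ is faithful, irreducible and a little bigger than $G$, there is a dense open $U \subseteq V$ on which $G$ acts freely; see \cite{GG:irred}, \cite{GurLawther} and the references there for precise statements in all characteristics. The reason for wanting such a $U$ is that $U \to U/G$ is a versal torsor. The varieties $U/G$ approximate the classifying stack $BG$, and one would like to know how complicated they can be.

Counting points suggests that they are very simple: by Lang's theorem, over a finite field $BG$ has $1/|G|$ points. The geometric form of this count is the \emph{expected class formula}
\begin{equation} \label{formula} \tag{$*$}
\{BG\} = \{G\}^{-1}
\end{equation}
in the Grothendieck ring of stacks, see \cite{BD}, \cite{Ek:stacks}. It holds for special groups such as $\SL_n$. It has also been proved for $\PGL_2$ and $\PGL_3$ \cite{Bergh}, for $\SO_n$ \cite{TV}, and for $G_2$, $\Spin_7$ and $\Spin_8$ \cite{PT}. We show that it fails for projective linear groups. Write $\LL$ for the class of the affine line.

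\begin{specthm} \label{MT}
Over $\C$, we have $\{B\PGL_8\} \ne \{\PGL_8\}^{-1}$. Indeed, there are no $f, g \in \Z[\LL]$ with $f \ne 0$ and $f \cdot \{B\PGL_8\} = g$. The same is true for $\PGL_n$ whenever $n \ge 8$ is a power of $2$ and $n - 1$ is prime.
\end{specthm}

Concretely, let $X = \GL_{64}/\PGL_8$ be the variety of multiplications on $\C^{64}$ that make it a matrix algebra. Then $\{X\}\{\PGL_8\} \ne \{\GL_{64}\}$ in the Grothendieck ring of varieties.

A second sense in which $BG$ might be simple is that its motive is \emph{mixed Tate}, as defined by Totaro \cite{Totaro}. This property implies that the Chow ring of $BG$ does not depend on the base field. We disprove both in many more cases.

\begin{specthm} \label{MT.chow}
Let $p$ be a prime, and let $G$ be
\begin{enumerate}
\item \label{case.alg} the simple algebraic group $\SL_n/\mu_d$ over $\C$, where $p^3 \mid d \mid n$; or
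\item \label{case.fin} the finite simple group $\PSL_n(\F_r)$, where $p^3$ divides $d := \gcd(n, r-1)$.
\end{enumerate}
Then there is a finitely generated extension $K$ of $\C$ such that
\[
\CH^*(BG)/p \to \CH^*(BG_K)/p
\]
is not surjective. In particular, $BG$ is not mixed Tate.
\end{specthm}

Taking $d = n$ in \eqref{case.alg} covers $\PGL_n$ for every $n$ that is not cube-free. The two theorems have the following meaning for quotient varieties.

\begin{speccor} \label{quotients}
For $G$ as in Theorem \ref{MT.chow} there is an integer $c$ with the following property. Let $U$ be an invariant open subset of a representation, with complement of codimension at least $c$, such that $U \to U/G$ is a $G$-torsor over a variety. Then $U/G$ is not mixed Tate. If $G$ is as in Theorem \ref{MT}, then moreover $\{U/G\}$ is not a polynomial in $\LL$.
\end{speccor}

For example, the $m$-tuples of $n$-by-$n$ matrices that fail to generate the matrix algebra have codimension $(m-1)(n-1)$. So for large $m$ the class of the moduli space of simple $8$-dimensional modules over the free algebra on $m$ generators is not a polynomial in $\LL$. Its number of points over a finite field is nonetheless a polynomial in the size of the field \cite{Reineke}.

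The closest earlier results concern finite groups and tori. Ekedahl \cite{Ek:finite} showed that $\{BG\} \ne 1$ if $G$ is finite and the unramified Brauer group $\Brnr(BG)$ is nonzero, and Scavia \cite{Scavia:finite} gave examples using unramified cohomology of degree 3. Totaro \cite{Totaro} used unramified cohomology to find finite groups that are not mixed Tate. Scavia \cite{Scavia:tori} disproved \eqref{formula} for some non-split tori over fields that are not algebraically closed. We know of no earlier simple group over $\C$ for which either property was shown to fail. The usual test does not apply to our groups, since $\Brnr(BG) = 0$ for connected $G$ \cite{Saltman:generic}, \cite{Bogomolov} and for finite simple $G$ \cite{Kunyavskii}.

Our results do not decide whether $V/\PGL_n$ is stably rational; see \cite{Belmans} for recent work on that problem. We also do not decide \eqref{formula} for the values of $n$ not covered by Theorem \ref{MT}.

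\smallskip

Both proofs start from Saltman's observation \cite{Saltman:mult} that generic crossed products can carry unramified Brauer classes. The groups classifying these crossed products are centralizers in $\PGL_n$ (Section \ref{crossed.sec}). The fixed-point argument of Quillen and Duflot then yields Theorem \ref{MT.chow} (Section \ref{chow.sec}).

Theorem \ref{MT} needs more, because non-Tate contributions can cancel in the Grothendieck ring. We attach to each stack a rational function $\tau$ that counts 2-torsion in cohomology (Section \ref{tau.sec}). We cannot compute $\tau$ for $B\PGL_8$, but we show that it has a pole at a root of unity of order divisible by 14. Most strata of the adjoint representation cannot contribute to such a pole (Section \ref{regular.sec}). What remains is governed by the affine group of the field $\F_8$, and there Saltman's class forces a pole (Section \ref{affine.sec}). Section \ref{final.sec} combines these facts.

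\subsection*{Notation}
Varieties are over $\C$ and need not be irreducible. Groups are linear algebraic groups over $\C$ and need not be connected; $H^\circ$ is the identity component of $H$. We write $[X/H]$ for the quotient stack and $BH$ for $[\mathrm{pt}/H]$. An $H$-variety is \emph{induced} from an $H'$-variety $X'$ if it equals $H \times^{H'} X'$, in which case its quotient stack is $[X'/H']$.

The group $\Brnr(BH)$ is the Brauer group of a smooth projective model of $\C(V)^H$, for any generically free representation $V$. We put $\beta(H)$ for the dimension over $\F_2$ of its 2-torsion subgroup $\Brnr(BH)[2]$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Torsion and the Grothendieck ring} \label{tau.sec}

The Grothendieck ring $\KS$ of stacks with affine stabilizers is obtained from $\KV$ by inverting $\LL$ and all $\LL^d - 1$ with $d \ge 1$ \cite{Ek:stacks}. For $H \subseteq \GL_N$ we have
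\begin{equation} \label{torsor}
\{[X/H]\} = \{ (X \times \GL_N)/H \} / \{ \GL_N \}.
\end{equation}
When computing classes, we may cut $X$ into invariant locally closed pieces. Thus we may assume that the quotients by free actions appearing below are smooth quasi-projective varieties. A bijective equivariant morphism does not change the class of the quotient.

Passing to the total space of a vector bundle of rank $d$ multiplies the class by $\LL^d$. In particular, for every representation $V$ of $H$,
\begin{equation} \label{sphere}
(\LL^{\dim V} - 1) \{[X/H]\} = \{ [(X \times (V \setminus 0))/H] \}.
\end{equation}
Likewise, if $H = R \rtimes H'$ with $R$ unipotent, then $\{[X/H']\} = \LL^{\dim R} \{[X/H]\}$.

For $X$ smooth and projective, put
\[
\tau(X) := \sum\nolimits_i \dim_{\F_2} \bigl( H^i(X, \Z)[2] \bigr) \, t^i \qquad \text{and} \qquad q := t^2.
\]
The same formula defines an additive function on Chow motives with coefficients in $\Z_{(2)}$. The weight complex of Gillet--Soul\'e and Bondarko \cite{GS}, \cite{Bondarko} is an exact functor from Voevodsky's geometric motives to the homotopy category of bounded complexes of Chow motives, and it is the identity on Chow motives. Taking Euler characteristics extends $\tau$ to geometric motives. Applying this to motives with compact support extends $\tau$ to $\KV$. We have $\tau(\LL x) = q \, \tau(x)$, so we obtain a $\Z[\LL]$-linear map
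\[
\tau \colon \KS \to \Q(t), \qquad \tau(1) = 0.
\]
We abbreviate $\tau(\{[X/H]\})$ to $\tau[X/H]$. Two properties will be used repeatedly.
\begin{itemize}
\item If $X$ is a variety, then $\tau(X)$ is a polynomial of degree less than $2 \dim X$. This follows from the smooth projective case by resolution of singularities.
\item If $X$ is mixed Tate with coefficients in $\Z_{(2)}$, then $\tau(X) = 0$. Indeed, apply $H^i(-)[2]$ to the weight complex and take homology. This cohomological functor vanishes on Tate objects, hence on the thick subcategory they generate.
\end{itemize}

\begin{lem} \label{odd}
Let $H_0$ be a normal subgroup of finite odd index in $H$, and let $X$ be an $H$-variety. Suppose that
\begin{enumerate}
\item $H_0$ and $X$ are tori, and $H_0$ acts by translations via a homomorphism $H_0 \to X$; or
\item $H_0$ is finite abelian and acts trivially on $X$, and $X$ is a disjoint union of tori.
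\end{enumerate}
Then $\tau[X/H] = 0$.
\end{lem}

\begin{proof}
Embed $H$ in $\GL_N$ so that $H_0$ is diagonal. The variety $\GL_N/H_0$ is a torsor under a torus over an affine bundle over the flag variety, so it is mixed Tate. Hence so is $Y := (X \times \GL_N)/H_0$, in both cases. The group $H/H_0$ has odd order and acts freely on $Y$, so the motive of $(X \times \GL_N)/H$ with coefficients in $\Z_{(2)}$ is a summand of that of $Y$. Now use \eqref{torsor}.
\end{proof}

Call a finite group \emph{hypoelementary} if it has a normal 2-subgroup with cyclic quotient of odd order. Conlon's theorem \cite[\S81B]{CR} says that two finite $W$-sets have isomorphic permutation modules over $\Z_2$ if every hypoelementary subgroup of $W$ fixes the same number of points in both. The modules are then isomorphic over $\Z_{(2)}$ as well.

\begin{lem} \label{conlon}
Put $W := H/H^\circ$, and for $E \subseteq W$ let $H_E$ be the inverse image of $E$ in $H$. There are $a_E \in \Q$, indexed by the conjugacy classes of hypoelementary subgroups of $W$, such that
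\[
\tau[X/H] = \sum\nolimits_E a_E \, \tau[X/H_E]
\]
for every $H$-variety $X$. If $E$ is a maximal hypoelementary subgroup, then $a_E \ne 0$.
\end{lem}

\begin{proof}
The matrix of the numbers $|(W/E)^{E'}|$, for $E, E'$ hypoelementary, is triangular with nonzero diagonal. So there are unique $a_E$ with $\sum_E a_E |(W/E)^{E'}| = 1$ for all such $E'$. For $E'$ maximal this equation has only one term, so $a_{E'} \ne 0$. Clearing denominators and moving negative terms across gives $W$-sets $\Omega, \Omega'$, and $\Z_{(2)}[\Omega] \cong \Z_{(2)}[\Omega']$ by Conlon's theorem.

The group $W$ acts freely on $Y := (X \times \GL_N)/H^\circ$, which we may take to be smooth and equidimensional. A $W$-homomorphism $\Z_{(2)}[\Omega] \to \Z_{(2)}[\Omega']$ is a linear combination of $W$-orbits in $\Omega \times \Omega'$. It therefore defines a finite correspondence from $(Y \times \Omega)/W$ to $(Y \times \Omega')/W$, compatibly with composition. So these two varieties have isomorphic motives with coefficients in $\Z_{(2)}$. By duality the same holds with compact supports, and $\tau$ takes the same value on both. By \eqref{torsor}, this is the claim.
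\end{proof}

The next lemma is Ekedahl's argument from \cite{Ek:finite}.

\begin{lem} \label{leading}
As $t \to \infty$, we have $\tau(BH) = \beta(H) \, t^{-2\dim H - 2} + O(t^{-2 \dim H - 3})$.
\end{lem}

\begin{proof}
Let $V$ be generically free and let $\Xb$ be a smooth projective model of $\C(V)^H$, of dimension $e = \dim V - \dim H$. Then $\LL^{\dim V} \{BH\} - \{\Xb\}$ is a combination of classes of quotient stacks of dimension less than $e$. By \eqref{torsor}, $\tau$ of it is $O(t^{2e-3})$.

Since $\Xb$ is unirational, it is simply connected and $\Br(\Xb)$ is the torsion subgroup of $H^3(\Xb, \Z)$. By Poincar\'e duality $H^{2e-1}(\Xb, \Z) = 0$, and the torsion subgroup of $H^{2e-2}(\Xb, \Z)$ is dual to $\Br(\Xb)$. So $\tau(\Xb) = \beta(H) t^{2e-2} + O(t^{2e-3})$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Example: crossed products} \label{crossed.sec}

Let $G$ be as in Theorem \ref{MT.chow}, and let $k$ be $\C$ in case \eqref{case.alg} and $\F_r$ in case \eqref{case.fin}. Write $n = p^a m$ with $p \nmid m$, so $a \ge 3$. Put $\Gamma := (\Z/p)^a$ and decompose $k^n$ into blocks of dimension $m$ indexed by $\Gamma$.

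A character $\chi \colon \Gamma \to \mu_p$ defines an element of $\SL_n(k)$ that acts on the block $\gamma$ as the scalar $\chi(\gamma)$. These elements generate an elementary abelian $p$-subgroup $A$ of $G$. A matrix commutes with all of them up to scalars exactly when it permutes the blocks by a translation, and then the scalars lie in $\mu_p \subseteq \mu_d$. So the centralizer of $A$ in $G$ is
\begin{equation} \label{Z.def}
Z = \Zt/\mu_d, \qquad \text{where} \quad \Zt := \SL_n(k) \cap (\GL_m(k)^\Gamma \rtimes \Gamma).
\end{equation}
For $G = \PGL_{p^a}$, the $Z$-torsors are the crossed product algebras with group $\Gamma$, and the following lemma is essentially in \cite{Saltman:mult}.

\begin{lem} \label{saltman}
$\Brnr(BZ)$ contains an element of order $p$.
\end{lem}

\begin{proof}
Suppose first that $k = \C$. Choose an open subset $U$ of a representation on which $Z$ acts freely, with complement of codimension at least 2. The $\mu_d$-gerbe $[U/\Zt] \to U/Z$ defines a class $\alpha$ in $\Br(U/Z)$, which is a subgroup of the Brauer group of $K := \C(U/Z)$. We have $j\alpha = 0$ if and only if the gerbe carries a line bundle of weight $j$, that is, if and only if some character of $\Zt$ restricts to the $j$-th power map on $\mu_d$. The identity component of $\Zt$ contains $\mu_d$, and its character lattice $\Z^\Gamma/\Z(1, \ldots, 1)$ has no nonzero $\Gamma$-invariants. Hence $\alpha$ has order $d$.

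The extension $K' := \C(U/Z^\circ)$ of $K$ is Galois with group $\Gamma$. It splits $m\alpha$, because the determinant of one block is a character of $\Zt^\circ$ of weight $m$. Let $v$ be a discrete valuation of $K$ that is trivial on $\C$, with residue field $\kappa$, and let $\partial \in H^1(\kappa, \Q/\Z)$ be the residue of $m\alpha$. The inertia groups of $K'/K$ are cyclic, so the ramification index divides $p$. Therefore $p\partial$ vanishes on the residue field extension, which is abelian of exponent dividing $p$. It follows that $p^2 \partial = 0$. So $p^2 m \alpha$ is unramified, and its order is divisible by $p$ because $p^3 \mid d$.

Now suppose $k = \F_r$. We claim that $\mu_d \subseteq [\Zt, \Zt]$. Taking determinants of blocks maps $\Zt$ onto $M \rtimes \Gamma$, where $M$ consists of the $(b_\gamma) \in (k^\times)^\Gamma$ with product 1. The kernel $\SL_m(k)^\Gamma$ is perfect, as $r \ge 9$. The map $(b_\gamma) \mapsto \sum \gamma \otimes b_\gamma$ identifies $M/[M, \Gamma]$ with $\Gamma \otimes k^\times$, and it kills constant vectors because the elements of $\Gamma$ sum to zero. This proves the claim. So a faithful character of $\mu_d$ defines a class $\alpha \in H^2(Z, \C^\times)$ of order $d$.

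Suppose $x, y \in \Zt$ have scalar commutator $\lambda$. Then $x^p$ and $y^p$ are block diagonal with commutator $\lambda^{p^2}$. Taking the determinant of one block gives $\lambda^{p^2 m} = 1$. Thus $p^2 m \alpha$ vanishes on every abelian subgroup of $Z$, so it is unramified by Bogomolov's formula \cite{Bogomolov}. Again its order is divisible by $p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Centralizers and Theorem \ref{MT.chow}} \label{chow.sec}

Write $\Ch$ for Chow groups modulo $p$. For a field $K \supseteq \C$ and a smooth quotient stack $\cX$, let $\cC_K(\cX)$ be the cokernel of $\Ch^*(\cX) \to \Ch^*(\cX_K)$. It is a graded $\Ch^*(\cX)$-module, and it inherits pullbacks and proper pushforwards. The proof of the following proposition adapts the method of \cite{Quillen} and \cite{Duflot}, which was carried over to Chow rings in \cite{Totaro:book}.

\begin{prop} \label{centralizer}
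Let $A$ be an elementary abelian $p$-subgroup of a group $G$, with centralizer $Z$. If $\cC_K(BG) = 0$, then $\cC_K(BZ) = 0$.
\end{prop}

\begin{proof}
Embed $G$ in $\GL_N$ so that $A$ lies in the diagonal torus $D$. Let $S$ be the $p$-torsion subgroup of $D$, let $L$ be the centralizer of $A$ in $\GL_N$, and put $X := \GL_N/G$. Since taking $A$-invariants is exact, a comparison of tangent spaces shows that every $L$-orbit in the smooth variety $X^A$ is open. So $X_0 := L/Z$ is a connected component of $X^A$. Write $i \colon [X_0/S] \to [X/S]$ for the closed embedding.

The stack $[X/D]$ is an affine bundle over a flag bundle over $BG$, so $\cC_K[X/D]$ is a sum of $N!$ copies of $\cC_K(BG)$. The map $[X/S] \to [X/D]$ is an iterated $\Gm$-torsor whose first Chern classes are divisible by $p$, so it induces an isomorphism on $\Ch^*$ over every field. Thus $\cC_K[X/S] = 0$. As $L$ is a product of general linear groups, the same argument shows that $\cC_K[X_0/S]$ is a nonempty sum of copies of $\cC_K(BZ)$.

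The composite $i^* i_*$ is multiplication by the Euler class $e$ of the normal bundle. It remains to see that $e$ acts injectively on $\cC_K[X_0/S]$. Write $S = A \times A'$. Then $[X_0/S] = BA \times [X_0/A']$, so
\[
\cC_K[X_0/S] = \Ch^*(BA) \otimes \cC_K[X_0/A'],
\]
and $\Ch^*(BA)$ is a polynomial ring on generators of degree 1. We have $e = e_0 \otimes 1 + e'$, where the terms of $e'$ have positive degree in the second factor. Since $A$ has no nonzero fixed vectors in the normal bundle, $e_0$ is a product of nonzero linear forms. Filtering by the degree in the second factor proves injectivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT.chow}]
Suppose $\cC_K(BG) = 0$ for all finitely generated $K$. By the proposition, the same holds for the group $Z$ in \eqref{Z.def}. Following \cite{Totaro}, we deduce that $\Brnr(BZ)[p] = 0$, which contradicts Lemma \ref{saltman}.

Let $X = U/Z$ be a free quotient of an open subset of a representation, with smooth compactification $\Xb$. The ring $\Ch^*(X_K)$ is a quotient of $\Ch^*(BZ_K)$, so $\cC_K(X) = 0$ for all such $K$. By the localization sequence and induction on $\dim Y$, the map $\Ch_*(X) \otimes \Ch_*(Y) \to \Ch_*(X \times Y)$ is onto for every variety $Y$. Apply this to the graph of the inclusion $X \to \Xb$, and restrict to the generic point of the first factor. We find that, modulo $p$, the generic point of $\Xb$ is rationally equivalent over $\C(X)$ to a zero-cycle defined over $\C$. Evaluating $u \in \Br(\Xb)[p]$ on these two zero-cycles gives $u = 0$.

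For the last sentence of the theorem, recall from \cite{Totaro} that the Chow groups of a mixed Tate variety or quotient stack surject onto those over every extension field.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups that contribute no poles} \label{regular.sec}

For the rest of the paper, $n = 2^a$ with $a \ge 3$, and $\ell := n - 1$ is prime. Call an element of $\Q(t)$ \emph{regular} if it has no pole at any $t$ for which $q = t^2$ is a root of unity of order divisible by $2\ell$. The regular functions form a ring. It contains $q^{-1}$, and it contains $(q^d - 1)^{-1}$ whenever $2\ell \nmid d$.

\begin{lem} \label{toral}
If $H^\circ$ is a torus and $\ell$ does not divide $|H/H^\circ|$, then $\tau[X/H]$ is regular for every $H$-variety $X$.
\end{lem}

\begin{proof}
By Lemma \ref{conlon} we may assume that $H/H^\circ$ is solvable. We induct on $\dim H$ and then on $|H/H^\circ|$. If $H = 1$, then $\tau[X/H]$ is a polynomial. Otherwise choose a nontrivial normal diagonalizable subgroup $M$ of finite index, namely $H^\circ$ if $H$ is infinite and an abelian normal subgroup if $H$ is finite.

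Let $\chi_1, \ldots, \chi_s$ generate the character group of $M$, and put $V_i := \Ind_M^H \chi_i$. The dimension of $V_i$ is prime to $\ell$, so by \eqref{sphere} we may replace $X$ by $X \times \prod (V_i \setminus 0)$. Stratify this variety by recording, for each $i$, the set of $M$-weight spaces of $V_i$ in which the component is nonzero.

On the stratum $Y$ where all components are nonzero, $M$ acts freely. So $[Y/H] = [(Y/M)/(H/M)]$, and induction applies. Since $H$ is transitive on the weights of each $V_i$, the stabilizer of any other stratum is a proper subgroup $H' \supseteq M$. The $H$-orbit of that stratum is induced from $H'$, and induction applies again.
\end{proof}

A \emph{block group} is a group of the form
\[
H = \bigl( (\GL_{m_1} \times \cdots \times \GL_{m_s}) \rtimes W \bigr) / \Gm, \qquad \sum m_i \le n,
\]
where $W$ is a group of permutations of the indices preserving the $m_i$, and $\Gm$ is embedded as the scalars. We call the $m_i$ the \emph{block sizes}.

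Let $O$ be a $W$-orbit of indices and let $H$ act by conjugation on $V := \bigoplus_{i \in O} \slie_{m_i}$. We stratify $V$ by Jordan type, as follows. Given an element in Jordan form, let $e$ be its nilpotent part. Let $\z \subseteq V$ consist of the elements that are scalar on each of its generalized eigenspaces in each block. Let $\z' \subseteq \z$ be the open subset where the scalars belonging to the same block are distinct. Then $V$ is a disjoint union of finitely many strata $H \cdot (\z' + e)$. By uniqueness of the Jordan decomposition, the map
\begin{equation} \label{jordan}
H \times^{H'} (\z' + e) \to H \cdot (\z' + e)
\end{equation}
is bijective, where $H'$ is the subgroup of $H$ that fixes $e$ and normalizes $\z$.

The usual description of the centralizer of a matrix gives $H' = R \rtimes H''$, where $R$ is unipotent and $H''$ is again a block group. The blocks of $H''$ are those of $H$ outside $O$, together with one for each generalized eigenspace and each size of Jordan block in it; the size of this new block is the number of such Jordan blocks. The finite part $W''$ of $H''$ permutes generalized eigenspaces having the same partition, and its order divides $|W| \prod m_i!$. Except for the stratum $\{0\}$, we have $\dim H'' < \dim H$.

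\begin{prop} \label{blocks}
Let $H$ be a block group such that all block sizes are less than $\ell$ and $\ell \nmid |W|$. Then $\tau[X/H]$ is regular for every $H$-variety $X$.
\end{prop}

\begin{proof}
We induct on $\dim H$. If all block sizes are 1, this is Lemma \ref{toral}. Otherwise take $V$ as above for an orbit $O$ of blocks of size $m > 1$, so $\dim V = |O|(m^2 - 1)$. As $|O|$ divides $|W|$, this dimension is divisible by $\ell$ only if $m = \ell - 1$. In that case $|O| = 1$ and $\dim V$ is odd. So $2\ell \nmid \dim V$, and by \eqref{sphere} we may replace $X$ by $X \times (V \setminus 0)$.

By \eqref{jordan}, each nonzero Jordan stratum contributes a power of $q$ times $\tau[(X \times \z')/H'']$. The group $H''$ satisfies the hypotheses of the proposition and has smaller dimension, so this is regular.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Example: the affine group of a finite field} \label{affine.sec}

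Index the standard basis of $\C^n$ by the field $\F_n$. Inside the symmetric group $S_n$, put
\[
\Gamma := (\F_n, +), \qquad C := \F_n^\times, \qquad F := \Gamma \rtimes C.
\]
The group $F$ is simply transitive on ordered pairs of distinct indices. The group $C$ has prime order $\ell$ and acts irreducibly on $\Gamma$. So a proper subgroup of $F$ either lies in $\Gamma$ or is conjugate to $C$.

Let $T$ be the diagonal torus of $\PGL_n$, which has dimension $\ell$. For $E \subseteq S_n$, write $TE$ for the subgroup $T \rtimes E$ of $\PGL_n$.

\begin{lem} \label{beta}
$\ell \, \beta(TF) > \beta(T\Gamma)$.
\end{lem}

\begin{proof}
The group $T\Gamma$ is the centralizer \eqref{Z.def} for $G = \PGL_n$. By the proof of Lemma \ref{saltman}, $(n/2)\alpha$ is a nonzero element of $\Brnr(BT\Gamma)[2]$. It is the restriction of a 2-torsion class $u$ on $BTF$, because $\alpha$ comes from $B\PGL_n$. As $[TF : T\Gamma]$ is odd, $u$ is the corestriction of $(n/2)\alpha$, so it is unramified. Hence $\beta(TF) \ge 1$.

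On the other hand $H^2(BT\Gamma, \Q) = 0$, so $\Brnr(BT\Gamma)$ embeds in $H^3(BT\Gamma, \Z)$. The character lattice of $T$ is the augmentation ideal $I$ of $\Z[\Gamma]$. The Hochschild--Serre spectral sequence has two terms in total degree 3, namely $H^3(\Gamma, \Z) \cong (\Z/2)^{a(a-1)/2}$ and $H^1(\Gamma, I) \cong \Z/n$. Therefore $\beta(T\Gamma) \le a(a-1)/2 + 1 < \ell$.
\end{proof}

The next proposition is the heart of the proof of Theorem \ref{MT}.

\begin{prop} \label{pole}
$\tau(BTF)$ is not regular.
\end{prop}

\begin{proof}
For a $TF$-variety $X$, put
\[
\sigma(X) := \ell \, \tau[X/TF] - \tau[X/T\Gamma].
\]
This function is additive on invariant stratifications, and it is multiplied by $q^d$ on passing to an equivariant vector bundle of rank $d$. It vanishes in the following two situations.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item \label{neg.1} $X$ is induced from a subgroup of $T\Gamma$. As $T\Gamma$ is normal of index $\ell$, the stack $[X/T\Gamma]$ is then a disjoint union of $\ell$ copies of $[X/TF]$.
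\item \label{neg.2} $X$ is induced from a $TC$-variety $X'$ that is a torus on which $T$ acts by translations via a homomorphism. Then $[X/TF] = [X'/TC]$ and $[X/T\Gamma] = [X'/T]$, and Lemma \ref{odd} applies to both.
\end{enumerate}
We use this to find a small denominator for $\sigma(\mathrm{pt})$, in three steps.

\subsubsection*{Step 1}
Let $V$ be the space of $n$-by-$n$ matrices with zero diagonal. It has dimension $n\ell$, and $TF$ acts on it by conjugation. Stratify $V$ by the set of positions of the nonzero entries. Each stratum is a torus on which $T$ acts by translations. The only $F$-invariant strata are $\{0\}$ and the open torus $V'$. The orbit of any other stratum is covered by \eqref{neg.1} or \eqref{neg.2}. Hence
\[
(q^{n\ell} - 1) \, \sigma(\mathrm{pt}) = \sigma(V').
\]

\subsubsection*{Step 2}
The diagonal torus $D$ of $\GL_n$ acts on $V'$ by left multiplication, and $TF$ normalizes this action. The pair $(\delta, s) \in D \times T$ multiplies the $(i,j)$ entry by $\delta_i s_i s_j^{-1}$. If this is 1 for all $i \ne j$, then $s$ is scalar (as $n \ge 3$) and $\delta = 1$. So $D \times T$ acts freely on $V'$, and $X := V'/D$ is a torus on which $T$ acts freely.

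Consider the $TF$-equivariant vector bundle $V' \times^D \C^n$ over $X$. Stratify it by the set of nonzero coordinates in $\C^n$. Again each stratum is a torus on which $T$ acts by translations. The only $F$-invariant strata are the zero section $X$ and the open stratum, which is isomorphic to $V'$. As before, we get
\[
\sigma(V') = (q^n - 1) \, \sigma(X).
\]

\subsubsection*{Step 3}
We claim that $\sigma(X)$ is a polynomial in $t$. The group $F$ acts by automorphisms on the torus $Y := X/T$, and $\sigma(X) = \ell \, \tau[Y/F] - \tau[Y/\Gamma]$. Stratify $Y$ by the stabilizer in $\Gamma$.

A subgroup of $\Gamma$ other than 1 and $\Gamma$ has normalizer $\Gamma$ in $F$, so the corresponding strata contribute zero by \eqref{neg.1}. The fixed locus $Y^\Gamma$ is a closed subgroup of $Y$, hence a disjoint union of tori, so it contributes zero by Lemma \ref{odd}. Finally, let $Y_1$ be the quotient by $\Gamma$ of the locus where $\Gamma$ acts freely. This locus contributes $\ell \, \tau[Y_1/C] - \tau(Y_1)$. Since $C$ has prime order and $\{BC\} = 1$, we have
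\[
\{[Y_1/C]\} = \{ (Y_1 \setminus Y_1^C)/C \} + \{ Y_1^C \},
\]
which is the class of a variety. This proves the claim.

\smallskip
Combining the three steps,
\[
\sigma(\mathrm{pt}) = \frac{q^n - 1}{q^{n\ell} - 1} \, \sigma(X), \qquad \sigma(X) \in \Z[t].
\]
So the poles of $\sigma(\mathrm{pt})$ are simple, and at each of them $q$ has order $2^j \ell$ for some $j \ge 0$.

Suppose now that $\tau(BTF)$ is regular. As $\tau(BT\Gamma)$ is regular by Lemma \ref{toral}, so is $\sigma(\mathrm{pt})$. Only $j = 0$ can then occur, so $(q^\ell - 1)\sigma(\mathrm{pt})$ is a polynomial. But by Lemma \ref{leading},
\[
(q^\ell - 1) \, \sigma(\mathrm{pt}) = \bigl( \ell \, \beta(TF) - \beta(T\Gamma) \bigr) \, t^{-2} + O(t^{-3}) \quad \text{as $t \to \infty$,}
\]
and the coefficient of $t^{-2}$ is nonzero by Lemma \ref{beta}. No polynomial has such an expansion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
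\section{Conclusion of the proof of Theorem \ref{MT}} \label{final.sec}

Put $G := \PGL_n$, and write $f \equiv g$ if $f - g$ is regular. We show that $\tau(BG) \ne 0$.

\subsubsection*{From $G$ to the normalizer of $T$}
Apply \eqref{sphere} to $V = \slie_n$, and stratify $V \setminus 0$ by Jordan type as in \eqref{jordan}. The regular semisimple stratum contributes $[\tor'/TS_n]$, where $\tor$ is the space of diagonal matrices of trace zero and $\tor'$ is the subset with distinct entries.

For every other stratum, $\ell \nmid |W''|$. Indeed, otherwise there would be $\ell = n-1$ eigenvalues with the same partition, which forces all eigenvalues to be simple. Similarly, $H''$ has a block of size at least $\ell$ only for the stratum of semisimple matrices with eigenvalue multiplicities $\ell$ and 1. That stratum has quotient $\Gm \times B\GL_\ell$, on which $\tau$ vanishes. Proposition \ref{blocks} applies to all the remaining strata, so
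\[
(q^{n^2 - 1} - 1) \, \tau(BG) \equiv \tau[\tor'/TS_n].
\]

\subsubsection*{From $S_n$ to $F$}
Let $E$ be a hypoelementary subgroup of $S_n$ of order divisible by $\ell$. An $\ell$-cycle generates its own centralizer in $S_n$, so $E$ is the semidirect product of a 2-group $Q$ and a group generated by an $\ell$-cycle.

If $Q$ fixes the point fixed by the cycle, then its orbits on the other $\ell$ points have equal size, so $Q = 1$. Otherwise $E$ is 2-transitive. In that case a minimal normal subgroup of $E$ inside the center of $Q$ is transitive and abelian. It is therefore its own centralizer, so it equals $Q$. Thus $Q$ is elementary abelian of order $n$, and the cycle permutes its nonidentity elements transitively.

We conclude that $E$ is conjugate to $C$ or to $F$. In particular, $F$ is a maximal hypoelementary subgroup. By Lemmas \ref{conlon} and \ref{toral},
\[
\tau[\tor'/TS_n] \equiv a_F \, \tau[\tor'/TF] + a_C \, \tau[\tor'/TC], \qquad a_F \ne 0.
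\]

\subsubsection*{From $\tor'$ to a point}
Stratify $\tor$, which has dimension $\ell$, by the partition of $\F_n$ into sets of equal entries. Only three partitions are $C$-invariant. They correspond to $\tor'$, to $\{0\}$, and to the punctured line on which the entries indexed by $\F_n^\times$ are equal. The last of these has stabilizer $C$ in $F$ and contributes $(q - 1) \tau(BTC)$, and $\tau(BTC) = 0$ by Lemma \ref{odd}. Strata whose stabilizer has order prime to $\ell$ contribute regular functions by Lemma \ref{toral}. Hence
\[
\tau[\tor'/TC] \equiv 0 \qquad \text{and} \qquad \tau[\tor'/TF] \equiv (q^\ell - 1) \, \tau(BTF).
\]

\smallskip
Altogether,
\[
(q^{n^2 - 1} - 1) \, \tau(BG) \equiv a_F \, (q^\ell - 1) \, \tau(BTF).
\]
The factor $a_F(q^\ell - 1)$ is a unit in the ring of regular functions, so by Proposition \ref{pole} the right side is not regular. Therefore $\tau(BG) \ne 0$.

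If $f \cdot \{BG\} = g$ with $f, g \in \Z[\LL]$, then applying $\tau$ gives $f(q) \, \tau(BG) = 0$, so $f = 0$. Since $\{G\} = \{\GL_n\}/(\LL - 1)$ is a nonzero polynomial in $\LL$, formula \eqref{formula} fails. This proves Theorem \ref{MT}. $\hfill\qed$

\begin{proof}[Proof of Corollary \ref{quotients}]
Over every field, $\Ch^i(U/G) = \Ch^i(BG)$ for $i < c$. So for large $c$, Theorem \ref{MT.chow} shows that the Chow groups of $U/G$ grow under some field extension, and $U/G$ is not mixed Tate.

For $G$ as in Theorem \ref{MT}, let $V$ be the representation containing $U$. Then
\[
q^{-\dim V} \tau(U/G) = \tau(BG) + O(t^{-2c}) \quad \text{as $t \to \infty$.}
\]
Since $\tau(BG)$ is a nonzero rational function, $\tau(U/G) \ne 0$ once $c$ is large. As $\tau$ vanishes on $\Z[\LL]$, the class $\{U/G\}$ does not lie in $\Z[\LL]$.
\end{proof}

\end{document}
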